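\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{example}{Example}

\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}
\def\bB{\mathbb{B}}
\def\bC{\mathbb{C}}
\def\bD{\mathbb{D}}
\def\bP{\mathbb{P}}
\def\bZ{\mathbb{Z}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}
\def\bm{\mathbf{m}}

\title[Hyperbolicity of the Thurston orbifold]{Hyperbolicity of the Thurston orbifold and of Galois closures of iterates}
\author{Claude}
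\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:\bP^N\to\bP^N$ be an endomorphism of degree at least two, and let $X_n$ be the Galois closure of $f^n$. We prove that if $f$ has empty exceptional set and is not a Latt\`es map, then $X_n$ is Kobayashi hyperbolic and of general type for all large $n$. For arbitrary $f$, the tower $(X_n)$ defines an orbifold, which is Thurston's orbifold when $f$ is a postcritically finite rational function. We show that it is complete hyperbolic outside the exceptional set if and only if $f$ preserves no fibration with parabolic fibers of positive dimension. This extends the Douady--Hubbard dichotomy to every dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N\ge1$ and let $f:\bP^N\to\bP^N$ be an endomorphism of degree $d\ge2$. Its postcritical set is $P_f:=\bigcup_{n\ge1}f^n(\Crit(f))$, and $f$ is \emph{postcritically finite} (PCF) if $P_f$ is algebraic. Its \emph{exceptional set} $E$ is the largest proper algebraic subset with $f^{-1}(E)=E$. This set is empty for a Zariski-general $f$. We put $X^\circ:=\bP^N\setminus E$.

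In dimension one, the basic object attached to a PCF map is its Thurston orbifold. By Douady--Hubbard~\cite{DH}, it is hyperbolic unless $f$ is a power, Chebyshev or Latt\`es map. In higher dimension, hyperbolicity has been studied for the complement $\bP^N\setminus P_f$, which amounts to making all orbifold weights infinite. It appears as a hypothesis in work of Forn\ae ss--Sibony~\cite{FS} and Astorg~\cite{Astorg}. Sun and Zhao~\cite{SZ} recently proved that the complement is taut unless $f$ is a monomial power map or preserves a fibration. They map it to a torus by means of units and apply a deep theorem of Yamanoi~\cite{Yamanoi}. Orbifold discs may meet $P_f$, so this method does not reach them. In this paper we prove the dichotomy for the orbifold itself. We do not assume that $f$ is PCF.

Let $\varpi_n:X_n\to\bP^N$ be the \emph{Galois closure} of $f^n$, that is, the normalization of $\bP^N$ in the Galois closure of the field extension defined by $f^n$. It is a finite Galois cover by a normal projective variety. Our first result concerns these varieties.

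\begin{mainthm}\label{thm:A}
Assume that $E=\varnothing$. Then exactly one of the following holds:
\begin{enumerate}
\item $f$ is a Latt\`es map;
\item $X_n$ is Kobayashi hyperbolic and of general type for all large $n$.
\end{enumerate}
\end{mainthm}

To treat all maps we need some terminology. A holomorphic map to $\bP^N$ is an \emph{orbifold map} if it lifts to $X_n$ for every $n$. For a prime divisor $D$, let $e_f(D)$ be the ramification index of $f$ along $D$, and put
\[
\nu_n(D):=\operatorname{lcm}\{e_{f^n}(D')\mid f^n(D')=D\},\qquad \nu(D):=\sup_n\nu_n(D)\le\infty.
\]
When $N=1$ and $f$ is PCF, $\nu$ is the weight function of~\cite{DH}, and our nonconstant orbifold maps are the usual ones. We say that \emph{the Thurston orbifold is complete hyperbolic} if the topology of $X^\circ$ is induced by a distance whose closed balls are compact and for which every orbifold map $\bD\to X^\circ$ is $1$-Lipschitz. Here $\bD$ carries the Poincar\'e distance.

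An \emph{invariant fibration} is a dominant rational map $\pi:\bP^N\dashrightarrow Y$ with connected fibers such that $\pi\circ f=g\circ\pi$ for some rational self-map $g$ of $Y$. We allow $Y$ to be a point, and $\pi$ to be the identity. We call $\pi$ \emph{parabolic} if
\begin{equation}\label{eq:parabolic}
\nu(f(D))=e_f(D)\,\nu(D)\quad\text{for every prime divisor $D$ dominating $Y$.}
\end{equation}
When $Y$ is a point this is the classical condition for a parabolic orbifold; see \cite{DH}, and \cite{DS02,Rong} in higher dimension.

\begin{example}
Let $N\ge2$ and let $f$ extend a homogeneous polynomial map of $\bC^N$. The projection from the origin to the hyperplane at infinity is a parabolic fibration. For $x\in\bC^N\setminus P_f$, the entire curve $\zeta\mapsto e^\zeta x$ is an orbifold map.
\end{example}

\begin{mainthm}\label{thm:B}
For every endomorphism $f$ of $\bP^N$ of degree at least two, the following are equivalent:
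\begin{enumerate}
\item the Thurston orbifold is complete hyperbolic;
\item every orbifold map $\bC\to X^\circ$ is constant;
\item $f$ has no parabolic fibration with fibers of positive dimension.
\end{enumerate}
They hold whenever some $X_n$ is of general type. If they hold and $E$ is finite, then $X_n$ is Kobayashi hyperbolic for all large $n$.
\end{mainthm}

When hyperbolicity fails, one fibration accounts for the failure.

\begin{mainthm}\label{thm:C}
Let $\pi:\bP^N\dashrightarrow Y$ be a parabolic fibration with $r:=\dim Y$ minimal. For a suitable model of $Y$, the map $\pi$ is holomorphic on $X^\circ$, and:
\begin{enumerate}
\item there is a surjective holomorphic map $\Psi:\bC^r\times\bC^{N-r}\to X^\circ$ with discrete fibers such that each $\Psi(w',\cdot)$ is an orbifold map into a fiber of $\pi$;
\item every orbifold map $\bC\to X^\circ$ not contained in $P_f$ takes values in a fiber of $\pi$.
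\end{enumerate}
Moreover, $\pi$ is unique up to birational equivalence.
\end{mainthm}

For the postcritical complement we obtain the following.

\begin{maincor}\label{cor:D}
Let $f$ be PCF, with no parabolic fibration with fibers of positive dimension. Then $\bP^N\setminus P_f$ is complete Kobayashi hyperbolic, and is hyperbolically embedded in $\bP^N$ modulo $E$.
\end{maincor}

The Green--Griffiths--Lang conjecture predicts that entire curves in a variety of general type are confined to a proper subvariety, and Campana~\cite{Campana} extended it to orbifolds. A proof for surfaces has just appeared~\cite{Surfaces}; in higher dimension it is open, and orbifolds with small weights may have no jet differentials at all~\cite{CDR}. Theorem~\ref{thm:B} confirms the prediction for Thurston orbifolds in every dimension, with the explicit exceptional locus $E$. Theorem~\ref{thm:C} is the picture suggested by Campana's theory of the core. In dimension one, the relation between Galois closures and orbifolds is classical; see for instance~\cite{Pakovich}.

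Three limitations should be noted. When $E$ is infinite, our statements concern the whole tower and not a single $X_n$. We prove that hyperbolicity implies general type only when $E=\varnothing$; for finite $E$ it follows from Theorem~\ref{thm:B} and the recent work of Qin--Tian~\cite{QT}, which we do not use. Finally, Corollary~\ref{cor:D} says nothing about Latt\`es maps, whose postcritical complements are hyperbolic by~\cite{SZ}.

\subsection{Strategy and plan}
We work in the coordinates given by the Poincar\'e map $\Psi:\bC^N\to X^\circ$ of a repelling periodic point. Every orbifold disc lifts through $\Psi$. If the lifts are not locally bounded, a rescaling of Wiman--Valiron type (see \cite{Hayman}) produces an orbifold entire curve of the form $\Psi(c_1e^{a_1\zeta},\dots,c_Ne^{a_N\zeta})$.

The main point is that the preimages of this curve are \emph{exponential polynomials with exponents in a fixed finite set}. The proof uses the homogeneous lifting behind Ueda's normality theorem~\cite{Ueda}. We then spread the curve by backward iteration, following the dense-or-nothing principle of Sun--Zhao~\cite{SZ}, and obtain a large family of curves in a space of finite dimension. These curves cannot cross transversally the divisors which witness the failure of \eqref{eq:parabolic}. By Sard's theorem, a general one avoids all these divisors on a half-plane. At this stage the unit maps of~\cite{SZ} become available, and Borel's lemma yields a parabolic fibration.

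Section~\ref{sec:orbifold} sets up the orbifold and treats Latt\`es maps. Section~\ref{sec:poincare} contains the lifting and rescaling arguments, and Section~\ref{sec:exp} constructs the fibration. The main results are proved in Section~\ref{sec:proofs}.

\section{The Thurston orbifold}\label{sec:orbifold}

\subsection{Preliminaries}\label{subsec:prelim}
We use the following standard facts; see \cite{DS10}. Let $\hat f$ be a homogeneous lift of $f$ to $\bC^{N+1}$. The Green function $G$ satisfies $G\circ\hat f=dG$, and $G-\log\|\cdot\|$ is bounded. The Green current $T$ has continuous local potentials. The equilibrium measure $\mu$ gives no mass to pluripolar sets, and
\begin{equation}\label{eq:equi}
d^{-nN}(f^n)^*\delta_a\longrightarrow\mu\qquad\text{for every }a\notin E.
\end{equation}
The repelling periodic points lying in $\operatorname{supp}\mu$ are equidistributed with respect to $\mu$ \cite{BD99,DNT}. In particular they are Zariski dense.

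For a hypersurface $H$ and a point $a$, B\'ezout's theorem gives
\begin{equation}\label{eq:bezout}
\#\bigl(H\cap f^{-n}(a)\bigr)\le d^{n(N-1)}\deg H.
\end{equation}
A point outside $P_f$ has $d^{nN}$ distinct preimages under $f^n$. Applying \eqref{eq:bezout} to a hypersurface containing $E$, we get $E\subset P_f$.

A subset of a complex manifold is \emph{thin} if it is contained in a countable union of locally closed submanifolds of smaller dimension. Thin subsets of $\bP^N$ have $\mu$-measure zero. We use Sard's theorem in the following form: the values taken by a holomorphic map between manifolds at the points where it is not a submersion form a thin set.

\subsection{Orbifold maps}
The cover $\varpi_n$ is unramified outside the critical values of $f^n$, and its ramification index over a prime divisor $D$ is $\nu_n(D)$. The integers $\nu_n(D)$ and $e_f(D)\nu_n(D)$ divide $\nu_{n+1}(D)$ and $\nu_{n+1}(f(D))$ respectively. We call $D$ \emph{postcritical} if $\nu(D)>1$. A \emph{lift of $\varphi$ by $f^k$} is a holomorphic map $\varphi'$ with $f^k\circ\varphi'=\varphi$.

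\begin{lem}\label{lem:orbifold}
Let $\varphi:M\to\bP^N$ be a holomorphic map from a Riemann surface.
\begin{enumerate}
\item If $\varphi$ is a locally uniform limit of maps $\varphi_i$ which lift to $X_{n_i}$, where $n_i\to\infty$, then $\varphi$ is an orbifold map. The $\varphi_i$ may be defined on domains exhausting $M$.
\item If $\varphi$ is an orbifold map and $z\in M$, every point of $f^{-k}(\varphi(z))$ is the value at $z$ of a lift of $\varphi$ by $f^k$. Every lift defined on a connected open subset of $M$ extends to an orbifold map on $M$.
\item Let $\varphi$ be an orbifold map not contained in $D$. If $\varphi(z)\in D$ is a smooth point of the branch locus of $\varpi_n$ and $\nu_n(D)>1$, then $\nu_n(D)$ divides $\ord_z\varphi^*D$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The preimage of a small ball under a finite map embeds in a bounded domain. So for fixed $n$, the lifts of the $\varphi_i$ to $X_n$ form a normal family.

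(2) By Galois theory there is a finite surjective map $\sigma:X_{n+k}\to X_n$ with $f^k\circ\varpi_n\circ\sigma=\varpi_{n+k}$. The Galois group is transitive on the fibers of $\varpi_{n+k}$, so $\varphi$ lifts to $X_{n+k}$ through any point above $\varphi(z)$. Hence each $y\in f^{-k}(\varphi(z))$ lies on a lift of $\varphi$ by $f^k$ which itself lifts to $X_n$. There are at most $d^{kN}$ lifts of $\varphi$ by $f^k$. One of those through $y$ therefore works for every $n$, and is an orbifold map. Finally, a local lift agrees at each point with one of these finitely many orbifold maps, so it is the restriction of one of them.

(3) Above such a point, $\varpi_n$ is given in local coordinates by $(t_1,\dots,t_N)\mapsto(t_1^{\nu_n(D)},t_2,\dots,t_N)$.
\end{proof}

\subsection{Toy example: Latt\`es maps}\label{subsec:lattes}
Following \cite{BDu}, $f$ is a \emph{Latt\`es map} if $f\circ\sigma=\sigma\circ A$, where $A$ is affine and $\sigma:\bC^N\to\bP^N$ is the quotient by a complex crystallographic group. The ramification index $\nu'(D)$ of $\sigma$ is the same along all hypersurfaces over $D$. The semiconjugacy gives $\nu'(f(D))=e_f(D)\nu'(D)$, so $\nu_n(D)$ divides $\nu'(D)$. By Abhyankar's lemma and purity of the branch locus, the normalized pullback of $X_n$ by $\sigma$ is unramified over $\bC^N$, hence trivial. Thus $\sigma$ lifts to $X_n$, and no $X_n$ is hyperbolic.

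\subsection{Parabolic fibrations and defective divisors}
Invariant fibrations correspond to relatively algebraically closed subfields $L=\pi^*\bC(Y)$ of $\bC(\bP^N)$ with $f^*L\subset L$. By results of Nakayama and Meng--Zhang, in the form given in \cite[Lem.~3.1.4, 3.1.5]{SZ}, we may choose $Y$ normal and projective, with $g$ an endomorphism such that $g^*H_Y\sim dH_Y$ for an ample divisor $H_Y$. We always use such a model, and we take $\pi=\mathrm{id}$ when $\dim Y=N$.

A prime divisor $D$ is \emph{horizontal} if it dominates $Y$, that is, if $\ord_D$ vanishes on $L^*$. Otherwise it is \emph{vertical}. Since $L$ is algebraic over $f^*L$, the divisor $D$ is horizontal if and only if $f(D)$ is.

\begin{defi}
A prime divisor $D$ is \emph{defective} if $\nu(D)=1$ and $e_{f^n}(D)<\nu(f^n(D))$ for some $n$. The inequality then holds for all larger $n$.
\end{defi}

By a \emph{preimage} of $D$ we mean a component of some $f^{-n}(D)$, $n\ge0$.

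\begin{lem}\label{lem:divisors}
\begin{enumerate}
\item Only finitely many postcritical divisors are periodic. Only finitely many are preimages of a given prime divisor.
\item If $D\subset E$, then $\nu(D)=\infty$. Otherwise $D$ has infinitely many preimages.
\item A defective divisor has infinitely many preimages, and they are all defective.
\item An invariant fibration is parabolic if and only if every defective divisor is vertical.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The postcritical divisors form finitely many forward orbits. An orbit contains at most one cycle, and an infinite orbit passes at most once through a given divisor.

(2) If $D$ has finitely many preimages, then $f^{-1}$ permutes them. Hence $D\subset E$, and $(f^k)^*D=d^kD$ for some $k\ge1$, so $\nu(D)=\infty$. Conversely, a divisor in $E$ has finitely many preimages.

(3) If $f(D')=D$ and $\nu(D)=1$, then $e_f(D')=\nu(D')=1$. Now use (2).

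(4) Iterating \eqref{eq:parabolic} shows that a horizontal divisor is not defective. Conversely, suppose that no horizontal divisor is defective, and let $D$ be horizontal. If $D\subset E$, both sides of \eqref{eq:parabolic} are infinite. Otherwise, by (1) and (2), $D=f^n(D')$ with $n\ge1$ and $\nu(D')=1$. As $D'$ is not defective, $\nu(D)=e_{f^n}(D')$ and $\nu(f(D))=e_{f^{n+1}}(D')=e_f(D)\nu(D)$.
\end{proof}

\section{Poincar\'e maps and rescaling}\label{sec:poincare}

In this section and the next, we fix a parabolic fibration $\pi:\bP^N\dashrightarrow Y$, possibly the identity, and put $r=\dim Y$. Points of $\bC^N=\bC^r\times\bC^{N-r}$ are written $w=(w',w'')$. Likewise $\gamma=(\gamma',\gamma'')$ for maps to $\bC^N$; the prime does not denote a derivative.

\subsection{An adapted Poincar\'e map}
Let $C$ be the reduced critical hypersurface, and choose $l$ with $d^N\deg C\sum_{i>l}d^{-i}\le1/2$. Choose a repelling periodic point $p\in\operatorname{supp}\mu$ such that:
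\begin{itemize}
\item $p$ lies neither in $E$, nor in $f(C)\cup\dots\cup f^l(C)$, nor on a periodic postcritical divisor;
\item near $p$, the map $\pi$ is a holomorphic submersion to the smooth locus of $Y$.
\end{itemize}
Let $\ell$ be its period, and put $F:=f^\ell$.

By the Poincar\'e--Dulac theorem (see \cite[Appendix]{RR}), the germ of $F$ at $p$ is conjugate to a polynomial automorphism $\Lambda$ of $\bC^N$ which commutes with the semisimple part $\Lambda_s=\operatorname{diag}(\lambda_1,\dots,\lambda_N)$ of its linear part. Write $\Lambda=\Lambda_s\Lambda_u$. Then $\Lambda_u$ is unipotent, so $\Lambda_u^n(w)$ is a polynomial in $(n,w)\in\bZ\times\bC^N$. Put $a_i:=\log|\lambda_i|>0$.

We start the normalization in coordinates in which $\pi$ is the projection to $w'$. The homological operator preserves the space of jets whose first $r$ components depend only on $w'$. So the polynomial corrections, and the final passage to the limit, can be made among maps of this form. Hence the first $r$ components of $\Lambda$ define an automorphism $\Lambda'$ of $\bC^r$, in the same normal form.

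The conjugacy extends by the functional equation to holomorphic maps $\Psi:\bC^N\to\bP^N$ and $\Psi_Y:\bC^r\to Y$ with
\[
\Psi(0)=p,\qquad F\circ\Psi=\Psi\circ\Lambda,\qquad g^\ell\circ\Psi_Y=\Psi_Y\circ\Lambda',\qquad \pi\circ\Psi(w)=\Psi_Y(w').
\]
Both are biholomorphic near $0$. Fix a small ball $\bB$, for a suitable norm, such that $\Lambda^{-1}(\overline\bB)\subset\bB$ and $\Psi$ embeds a neighborhood of $\overline\bB$ in an affine chart, away from $E$. Put $B:=\Psi(\bB)$. The sets $\Lambda^n\bB$ exhaust $\bC^N$, and $\Psi=F^n\circ\Psi\circ\Lambda^{-n}$. Thus $\Psi$ is open, has discrete fibers, and its critical values lie in $P_f$. Its image is $\bigcup_nF^n(B)$, which equals $X^\circ$ by \eqref{eq:equi}. Since $\Psi$ is open and $\pi\circ\Psi$ is holomorphic, $\pi$ is holomorphic on $X^\circ$ by Riemann's extension theorem.

The next count goes back to Briend--Duval~\cite{BD01}.

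\begin{lem}\label{lem:unramified}
Let $K$ be the set of limits of sequences $(y_i)$ such that $F^{j_i}(y_i)=p$, $F^{j_i}$ is unramified at $y_i$, and $j_i\to\infty$. Then $\mu(K)\ge1/2$.
\end{lem}

\begin{proof}
Let $u_n$ be the number of points of $f^{-n}(p)$ at which $f^n$ is unramified. We have $u_n=d^{nN}$ for $n\le l$. By \eqref{eq:bezout}, at most $d^{(n+1)(N-1)}\deg C$ points of $f^{-n}(p)$ are critical values of $f$. Hence $u_{n+1}\ge d^N(u_n-d^{(n+1)(N-1)}\deg C)$, and $u_n\ge d^{nN}/2$ for all $n$. Give each unramified preimage the mass $d^{-nN}$. Any weak limit along multiples of $\ell$ is supported in $K$, has mass at least $1/2$, and is bounded by $\mu$.
\end{proof}

\subsection{Lifting through the Poincar\'e map}
Let $W_n\to\bC^N$ be the normalization of the pullback of $X_n\to\bP^N$ by $\Psi$.

\begin{lem}\label{lem:product}
\begin{enumerate}
\item If $D$ is vertical, then $\Psi^{-1}(D)$ is of the form $\Sigma\times\bC^{N-r}$.
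\item If $D$ is horizontal, then $\Psi$ has ramification index $\nu(D)$ along every component of $\Psi^{-1}(D)$.
\item There is a finite branched cover $W_n'\to\bC^r$ such that $W_n=W'_n\times\bC^{N-r}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tilde D$ be a component of $\Psi^{-1}(D)$. If its projection to $\bC^r$ has rank $r$ somewhere, then $D$ is horizontal, because $\Psi_Y$ has generic rank $r$. Otherwise $\tilde D$ is a union of fibers of this projection. This proves (1).

For (2), let $D_k$ be the prime divisor containing $\Psi(\Lambda^{-k}\tilde D)$, so that $F(D_{k+1})=D_k$. For large $k$, the ramification index of $\Psi$ along $\tilde D$ is $e_{F^k}(D_k)$. If all the $D_k$ were postcritical, they would form a cycle by Lemma~\ref{lem:divisors}(1). This cycle would contain $p$, contrary to the choice of $p$. So $\nu(D_k)=1$ for large $k$, and \eqref{eq:parabolic} gives $e_{F^k}(D_k)=\nu(D)$.

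By (1), (2), Abhyankar's lemma and purity, $W_n$ is unramified outside a hypersurface $\Sigma\times\bC^{N-r}$. On the complement it is the pullback of a covering of $\bC^r\setminus\Sigma$. Assertion (3) follows from the existence and uniqueness of the normal extension of a finite covering (Grauert--Remmert).
\end{proof}

Call a holomorphic map to $\bC^r$ \emph{liftable} if it lifts to every $W_n'$. As in Lemma~\ref{lem:orbifold}(1), the property of lifting to $W_n'$ passes to locally uniform limits. Lemma~\ref{lem:product}(3) has two consequences for a curve $\gamma=(\gamma',\gamma'')$.
\begin{itemize}
\item[(L1)] If $\gamma'$ is liftable, then $\Psi\circ\gamma$ is an orbifold map. In particular, so is each $\Psi(w',\cdot)$.
\item[(L2)] If $\Psi\circ\gamma$ lifts to $X_n$ and is not contained in the branch locus of $\varpi_n$, then $\gamma'$ lifts to $W_n'$.
\end{itemize}
For (L2), note that $\gamma$ lifts to the fiber product, and that this lift is not contained in the non-normal locus.

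\begin{lem}\label{lem:lift}
Let $M$ be $\bD$ or $\bC$, let $\varphi:M\to\bP^N$ be an orbifold map, and suppose that $\varphi(0)=\Psi(w)$. Then $\varphi=\Psi\circ\gamma$ for a holomorphic map $\gamma:M\to\bC^N$ with $\gamma(0)=w$. In particular $\varphi(M)\subset X^\circ$.
\end{lem}

\begin{proof}
After replacing $\varphi$ by a lift through $\Psi(\Lambda^{-k}w)$, we may assume that $w\in\bB$. Near $0$ put $\gamma=(\Psi|_\bB)^{-1}\circ\varphi$. By Lemma~\ref{lem:orbifold}(2), the germ $\Psi\circ\Lambda^{-n}\circ\gamma$ extends to a lift $\varphi_n$ of $\varphi$ by $F^n$.

The family $(\varphi_n)$ is normal, by Ueda's argument~\cite{Ueda}. Indeed, lift $\varphi$ to a map $\hat\varphi:M\to\bC^{N+1}\setminus\{0\}$. As $M$ is simply connected, $\varphi_n$ has a lift with $\hat f^{\ell n}\circ\hat\varphi_n=\hat\varphi$. Then $G\circ\hat\varphi_n=d^{-\ell n}G\circ\hat\varphi$, so $\|\hat\varphi_n\|$ is locally bounded above and below.

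Since $\varphi_n\to p$ near $0$, the convergence is locally uniform on $M$. On any disc $M'\Subset M$ we thus have $\varphi_n(M')\subset B$ for large $n$, and $\Lambda^n\circ(\Psi|_\bB)^{-1}\circ\varphi_n$ extends $\gamma$ to $M'$.
\end{proof}

\subsection{Wiman--Valiron rescaling}
Assume $r\ge1$. Let $\theta:\bC^r\to[0,1]$ be smooth, equal to $0$ near the origin and to $1$ outside a compact set. Put
\begin{equation}\label{eq:rho}
\rho:=\sum_{n\ge1}\theta\circ\Lambda'^{-n}-\sum_{n\ge0}(1-\theta)\circ\Lambda'^{n}.
\end{equation}
Then $\rho$ is smooth off the origin, tends to $-\infty$ at the origin, has compact sublevel sets, and satisfies $\rho\circ\Lambda'=\rho+1$. We compare it with the plurisubharmonic function $\rho_s(w'):=\max_{i\le r}a_i^{-1}\log|w_i|$. A nonzero point can be written $\Lambda'^nv$ with $0\le\rho(v)<1$. Since $\Lambda_u^{\pm n}$ is polynomial in $n$ and fixes $0$, we obtain
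\begin{equation}\label{eq:compare}
|\rho-\rho_s|\le C\log(2+|\rho|).
\end{equation}

\begin{lem}\label{lem:WV}
Let $\mathcal F$ be a family of holomorphic maps $\bD\to\bC^r$ which is bounded at $0$ but not locally bounded. There are $\beta_k\in\mathcal F$, integers $n_k\ge0$, and holomorphic maps $\tau_k:\{|\re\zeta|<k/2\}\to\bD$ such that a subsequence of $\Lambda'^{-n_k}\circ\beta_k\circ\tau_k$ converges locally uniformly on $\bC$ to
\[
\zeta\longmapsto(c_1e^{a_1\zeta},\dots,c_re^{a_r\zeta}),\qquad(c_1,\dots,c_r)\ne0.
\]
\end{lem}

\begin{proof}
Fix $M_0\ge0$ with $\rho(\beta(0))\le M_0$ for all $\beta\in\mathcal F$, and fix a large integer $k$. For $\beta\in\mathcal F$ and $t\le0$ put $M(t):=\sup_{|z|<e^t}\rho(\beta(z))$. For $j\ge1$, let $t_j$ be the first $t<0$ with $M(t)=M_0+jk$, and let $t_j=0$ if there is none. Put $\delta_j:=t_{j+1}-t_j$.

We have $\delta_1\le C_k$, with $C_k$ independent of $\beta$. Indeed, if $t_1<0$, then $\|\beta-\beta(0)\|$ is bounded above on $|z|<e^{t_2}$ and is bounded below at some point of $|z|\le e^{t_1}$, so Schwarz's lemma applies. If $\delta_{j+1}<(1-1/k)\delta_j$ held whenever $t_{j+1}<0$, we would get $|t_j|\le kC_k(1-1/k)^{j-1}$. This cannot hold for all $\beta$, because $\mathcal F$ is not locally bounded. So there are $\beta=\beta_k$ and $j$ with $t_{j+1}<0$ and $\delta_{j+1}\ge(1-1/k)\delta_j$. Put
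\[
u_-=t_j,\qquad u_0=t_{j+1},\qquad u_+=u_0+(1-1/k)\delta_j.
\]
Then $M(u_-)=M(u_0)-k$ and $M(u_+)\le M(u_0)+k$. Let $A$ be the affine function with $A(u_\pm)=M(u_0)\pm k$, and let $\kappa$ be its slope. Note that $A(u_0)\le M(u_0)+1$ and $\kappa|u_\pm-u_0|\ge k-1$.

For $n=\lfloor M(u_0)\rfloor$, the function $t\mapsto n+\sup_{|z|<e^t}\rho_s(\Lambda'^{-n}\beta(z))$ is convex. By \eqref{eq:compare} it differs from $M$ by $O(\log k)$ on $[u_-,u_+]$. Hence $M\le A+O(\log k)$ on this interval. Let $t_*\in[u_-,u_+]$ maximize $M(t)-A(t)-\kappa|t-u_0|/\sqrt k$. Comparison with $t=u_0$ gives $\kappa|t_*-u_0|=O(\sqrt k\log k)$. For large $k$, maximality therefore gives
\[
M(t_*+s/\kappa)\le M(t_*)+s+|s|/\sqrt k\qquad\text{for }|s|\le k/2.
\]
Choose $z_*$ with $|z_*|\le e^{t_*}$ and $\rho(\beta(z_*))=M(t_*)$. Put $\tau_k(\zeta)=z_*e^{\zeta/\kappa}$ and $n_k=\lfloor M(t_*)\rfloor$.

By Montel's theorem a subsequence converges to an entire map $c$ with $\rho(c(0))\ge0$ and $\rho(c(\zeta))\le1+\re\zeta$. The $i$-th component of $c$ is then bounded by $C(1+|\re\zeta|)^be^{a_i\re\zeta}$ for some $b$. Its product with $e^{-a_i\zeta}$ is a polynomial bounded on the imaginary axis, hence a constant.
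\end{proof}

\section{Exponential curves and unit maps}\label{sec:exp}

This section is devoted to the proof of the following.

\begin{thm}\label{thm:key}
Let $c(\zeta)=(c_1e^{a_1\zeta},\dots,c_re^{a_r\zeta},0,\dots,0)$ be nonconstant, and suppose that $\Psi\circ c$ is an orbifold map. Then $f$ has a parabolic fibration whose base has dimension less than $r$.
\end{thm}

Fix a countable algebraically closed field $k_0\subset\bC$ over which $f$ and $\pi$ are defined. A point of $\bP^N$, or an entire curve, is \emph{generic} if it is contained in no hypersurface defined over $k_0$. The non-generic points form a thin set which contains $P_f$, and $f$ preserves genericity. Defective divisors are preimages of postcritical ones. So they are defined over $k_0$, and there are countably many.

\subsection{A finite-dimensional family of curves}
Put $a_-:=\min_ia_i$ and $a_+:=1+\max_ia_i$. Let $V$ be the finite-dimensional space of maps
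\[
\gamma(\zeta)=\sum_\alpha v_\alpha e^{\alpha\zeta},\qquad v_\alpha\in\bC^N,
\]
where $\alpha$ runs over the elements of $\sum_i\bZ_{\ge0}a_i$ that are at most $2a_+$. Write $\ev(\gamma):=v_0$ for the constant term. It is the limit of $\gamma(\zeta)$ as $\re\zeta\to-\infty$.

\begin{lem}\label{lem:exp}
Suppose that $F^j\circ\Psi$ maps $v$ to $p$ and is biholomorphic near $v$. Then there is $\gamma\in V$ with $\ev(\gamma)=v$ and $F^j\circ\Psi\circ\gamma=\Psi\circ c$. Its component $\gamma'$ is nonconstant.
\end{lem}

\begin{proof}
Let $h:(\bC^N,0)\to(\bC^N,v)$ be the germ with $F^j\circ\Psi\circ h=\Psi$. On a left half-plane put $\gamma=h\circ c$. Since $\Psi_Y\circ\Lambda'^j\circ\gamma'=\Psi_Y\circ c'$, the map $\gamma'$ is nonconstant. By Lemma~\ref{lem:orbifold}(2), $\Psi\circ\Lambda^{-n}\circ\gamma$ extends to an entire lift $\varphi_n$ of $\Psi\circ c$ by $F^{n+j}$.

Let $n$ be large. On the half-plane $\re\zeta\le n/2$, the map $\Lambda^{-n-j}\circ c$ takes values in $\bB$. Indeed, $\Lambda_s^{-n-j}\circ c$ is $O(e^{-a_-n/2})$ there, while $\Lambda_u^{-n-j}$ is polynomial in $n$. Let $\hat\chi_n$ be the lift of $\Psi\circ\Lambda^{-n-j}\circ c$ to $\bC^{N+1}$ given by the affine chart containing $B$. On the half-plane, choose a lift $\hat\varphi_n$ of $\varphi_n$ with
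\[
\hat f^{\ell(n+j)}\circ\hat\varphi_n=\hat f^{\ell(n+j)}\circ\hat\chi_n.
\]
Then $G\circ\hat\varphi_n=G\circ\hat\chi_n$. Hence $C^{-1}\le\|\hat\varphi_n\|\le C$, with $C$ independent of $n$.

The same construction applies to the germs $\Psi\circ\Lambda^{-n}\circ h$ and $\Psi\circ\Lambda^{-n-j}$ at $0$, and the lift is unique up to a root of unity. So, far to the left, $\hat\varphi_n$ is the composition of $c$ with a holomorphic germ at $0$. It thus equals $\hat y_n+O(e^{a_-\re\zeta})$, where $\hat y_n$ represents the point $\Psi(\Lambda^{-n}v)$. The Phragm\'en--Lindel\"of principle, applied to $(\hat\varphi_n-\hat y_n)e^{-a_-(\zeta-n/2)}$, gives
\[
\|\hat\varphi_n(\zeta)-\hat y_n\|\le2Ce^{a_-(\re\zeta-n/2)}\qquad\text{for }\re\zeta\le n/2.
\]
Since $\Psi(\Lambda^{-n}v)\to p$, there is a constant $C_1$ such that $\varphi_n(\zeta)\in B$ when $n$ is large and $\re\zeta<n/2-C_1$. On this half-plane $\Lambda^n\circ(\Psi|_\bB)^{-1}\circ\varphi_n$ extends $\gamma$, and it is bounded by $e^{a_+n}$. So $\gamma$ is entire, bounded on left half-planes, and $O(e^{2a_+\re\zeta})$ for $\re\zeta\ge0$.

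Expand $h\circ c$ as a series in the $e^{\alpha\zeta}$, with $\alpha\in\sum_i\bZ_{\ge0}a_i$, and remove the terms with $\alpha\le2a_+$. Let $\alpha_1$ be the smallest element of this semigroup exceeding $2a_+$. The remainder, multiplied by $e^{-\alpha_1\zeta}$, is entire, bounded, and tends to $0$ as $\re\zeta\to+\infty$. It therefore vanishes.
\end{proof}

Let $\cP$ be the set of $\gamma\in V$ such that $\gamma'$ is nonconstant and $\Lambda'^j\circ\gamma'$ is liftable for every $j\ge0$. By (L1), for $\gamma\in\cP$ all the curves $F^j\circ\Psi\circ\gamma$ are orbifold maps.

\begin{lem}\label{lem:large}
The set $\ev(\cP)\subset\bC^N$ is not thin.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:unramified}, it suffices to show that $v\in\ev(\cP)$ whenever $x=\Psi(v)$ is a generic point of $K$. Let $y_i\to x$ and $j_i\to\infty$ be as in the definition of $K$. Since $\Psi$ is biholomorphic near $v$, we have $y_i=\Psi(v_i)$ with $v_i\to v$. Lemma~\ref{lem:exp} gives $\gamma_i\in V$ with $\ev(\gamma_i)=v_i$ and $F^{j_i}\circ\Psi\circ\gamma_i=\Psi\circ c$.

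Fix $j$ and $n$. For large $i$, the curve $\Psi\circ\Lambda^j\circ\gamma_i$ is a lift of $\Psi\circ c$, hence an orbifold map. It is not contained in the branch locus of $\varpi_n$, because its closure contains $F^j(y_i)$, which is close to the generic point $F^j(x)$. By (L2), $\Lambda'^j\circ\gamma_i'$ lifts to $W_n'$.

Translate $\zeta$ by a real number so that the largest nonconstant coefficient of $\gamma_i'$ has norm one. A subsequence converges to a nonconstant map $\gamma'$ with constant term $v'$, and $\Lambda'^j\circ\gamma'$ lifts to $W_n'$ for all $j$ and $n$. Thus $(\gamma',v'')\in\cP$.
\end{proof}

\subsection{A curve avoiding the defective divisors}

\begin{prop}\label{prop:avoid}
There are $\gamma\in\cP$ and a real number $x_0$ such that $\psi:=\Psi\circ\gamma$ is generic and meets no defective divisor on the half-plane $\re\zeta>x_0$.
\end{prop}

\begin{proof}
Among the connected locally closed submanifolds $Z\subset V$ for which $\ev(Z\cap\cP)$ is not thin, choose one of minimal dimension. By minimality, the image under $\ev$ of the intersection of $\cP$ with a thin subset of $Z$ is thin. So we can choose $\gamma\in Z\cap\cP$ outside any given thin subset of $Z$, with $\ev(\gamma)$ outside any given thin subset of $\bC^N$. We require first that $\ev|_Z$ be a submersion at $\gamma$ and that $\Psi(\ev\gamma)$ be generic. Then $\psi$ is generic.

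Let $\Omega\subset Z\times\bC$ be the open set of pairs $(\beta,\zeta)$ such that evaluation at $\zeta$, restricted to $Z$, is a submersion at $\beta$. The map $\epsilon:\Omega\to\bC^N$, $(\beta,\zeta)\mapsto\beta(\zeta)$, is a submersion.

Let $D$ be defective. Choose $j$ and $n$ with $e:=e_{F^j}(D)<\nu_n(F^j(D))$. Let $D^0\subset D$ be the dense Zariski-open set of smooth points $x$ such that $F^j(x)$ is a smooth point of the branch locus of $\varpi_n$, and $(F^j)^*F^j(D)=eD$ near $x$. For $\beta\in\cP$, the curve $\Psi\circ\beta$ does not meet $D$ transversally at a point of $D^0$. Otherwise the orbifold map $F^j\circ\Psi\circ\beta$ would meet $F^j(D)$ with multiplicity $e$, contradicting Lemma~\ref{lem:orbifold}(3).

Write $\Psi^{-1}(D)=H^0\cup H^1$, where $H^0$ is the set of points over $D^0$ at which $\Psi$ is unramified, and $H^1$ is the rest. Then $H^0$ is a smooth hypersurface. Since $D$ is not postcritical, $H^1$ is analytic of codimension at least two. Hence $\epsilon^{-1}(H^1)$ has dimension less than $\dim Z$, and its projection to $Z$ is thin. The critical values of the projection $\epsilon^{-1}(H^0)\to Z$ also form a thin set. We require $\gamma$ to lie outside these two sets, for every defective $D$.

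If $(\gamma,\zeta)\in\Omega$ and $\psi(\zeta)\in D$, then $(\gamma,\zeta)$ is a regular point of the projection $\epsilon^{-1}(H^0)\to Z$. This means that $\gamma$ is transverse to $H^0$ at $\zeta$, which we have excluded. So $\psi(\zeta)$ lies on no defective divisor when $(\gamma,\zeta)\in\Omega$.

Finally, choose $\xi_1,\dots,\xi_N\in T_\gamma Z\subset V$ with linearly independent constant terms. Then $\det(\xi_1(\zeta),\dots,\xi_N(\zeta))$ is a nonzero exponential polynomial with real exponents. It has no zeros on some half-plane $\re\zeta>x_0$, and $(\gamma,\zeta)\in\Omega$ there.
\end{proof}

We fix such a $\gamma$ and $\psi$. The \emph{order} of an entire curve or of a meromorphic function is that of its Nevanlinna characteristic.

\begin{lem}\label{lem:order}
The entire curve $\pi\circ\psi=\Psi_Y\circ\gamma'$ has infinite order.
\end{lem}

\begin{proof}
Let $\omega$ be a Fubini--Study form representing $H_Y$. Since $g^*H_Y\sim dH_Y$, the usual construction of the Green current gives a continuous function $u$ on $Y$ with the following property. For $\chi:\bC\to Y$, the measure $m_\chi:=\chi^*\omega+dd^c(u\circ\chi)$ is positive and $m_{g\circ\chi}=d\cdot m_\chi$. It depends continuously on $\chi$, and it computes the characteristic of $\chi$ up to a bounded term. In particular $m_\chi\ne0$ if $\chi$ is nonconstant.

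The maps $\beta_n:=\Lambda'^{-n}\circ\gamma'$ are exponential polynomials with exponents in a fixed finite set, since $\Lambda'^{-n}$ has bounded degree. Their coefficients tend to $0$. As $\Lambda'^n$ is $e^{O(n)}$-Lipschitz on the unit ball, the largest nonconstant coefficient of $\beta_n$ has norm at least $e^{-O(n)}$. So there are real numbers $t_n=O(n)$ such that a subsequence of $\beta_n(\cdot+t_n)$ converges to a nonconstant map $\beta$ with constant term $0$. The curve $\Psi_Y\circ\beta$ is nonconstant, and $\pi\circ\psi=g^{\ell n}\circ\Psi_Y\circ\beta_n$. Along the subsequence, $m_{\pi\circ\psi}$ therefore gives mass at least a constant times $d^{\ell n}$ to a disc of fixed radius centered at $t_n$.
\end{proof}

\subsection{Unit maps}
We recall the lemma of Borel and Nevanlinna \cite[Th.~1.51]{YY}. Let $\cK$ be either $\bC$ or the field of meromorphic functions of finite order on $\bC$. Suppose that $\sum_ih_ie^{g_i}=0$, where $h_i\in\cK$, the $g_i$ are entire, and $e^{g_i-g_j}\notin\cK$ for $i\ne j$. Then all the $h_i$ vanish.

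Let $D_0,\dots,D_{N+1}$ be distinct defective divisors, with equations $s_i$ over $k_0$. Put $u_i:=s_i^{\deg D_0}/s_0^{\deg D_i}$ for $1\le i\le N+1$. As in \cite[\S4.3]{SZ}, consider the unit map
\[
u=(u_1,\dots,u_{N+1}):\bP^N\dashrightarrow(\bC^*)^{N+1},
\]
the Zariski closure $\mathcal Y$ of its image, and the stabilizer $S$ of $\mathcal Y$. Since $\dim S\le N$, some nonzero character $\bm_0\in\bZ^{N+1}$ is trivial on $S$. The rational function $R_0:=u^{\bm_0}$ is nonconstant and defined over $k_0$. Its divisor is supported on $D_0\cup\dots\cup D_{N+1}$.

\begin{lem}\label{lem:borel}
Let $\chi$ be a generic entire curve such that each $u_i\circ\chi$ is the product of an element of $\cK$ and the exponential of an entire function. Then $R_0\circ\chi\in\cK$.
\end{lem}

\begin{proof}
Let $M:=\{\bm\in\bZ^{N+1}\mid u^\bm\circ\chi\in\cK\}$. Let $Q$ be a Laurent polynomial over $k_0$ vanishing on $\mathcal Y$. Write $Q=\sum Q_\kappa$, grouping the monomials according to their class $\kappa\in\bZ^{N+1}/M$. By the Borel--Nevanlinna lemma, each $Q_\kappa\circ u\circ\chi$ vanishes. Since $\chi$ is generic, $Q_\kappa$ vanishes on $\mathcal Y$. Thus the ideal of $\mathcal Y$ is homogeneous for the grading by $\bZ^{N+1}/M$. This means that $S$ contains the common kernel of the characters in $M$. Hence $\bm_0\in M$.
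\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Let $L_0:=\pi^*\bC(Y)\cap k_0(\bP^N)$, and put
\[
L_1:=\{R\in L_0\mid R\circ f^j\circ\psi\text{ has finite order for every }j\ge0\}.
\]
The field $L_1$ satisfies $f^*L_1\subset L_1$. It is relatively algebraically closed in $k_0(\bP^N)$, because a meromorphic function which is algebraic over functions of finite order has finite order. By Lemma~\ref{lem:order}, $L_1\ne L_0$. So $L_1$ defines an invariant fibration $\pi_1$ whose base has dimension less than $r$.

We claim that the function $R_0$ attached to any $N+2$ distinct defective divisors belongs to $L_1$.

First we show that $R_0\in L_0$. The $D_i$ are vertical for $\pi$, by Lemma~\ref{lem:divisors}(4). Let $w$ be a point with $\Psi(w)$ generic. By Lemma~\ref{lem:product}(1), the image under $\Psi$ of any line through $w$ in $\{w'\}\times\bC^{N-r}$ avoids the $D_i$. Lemma~\ref{lem:borel}, with $\cK=\bC$, shows that $R_0$ is constant on this image. Hence $R_0\circ\Psi$ does not depend on $w''$. So $R_0$ is algebraic over $\pi^*\bC(Y)$, and belongs to it.

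Next fix $j\ge0$, and let $\hat\Psi:\bC^N\to\bC^{N+1}\setminus\{0\}$ be a holomorphic lift of $\Psi$. The nonzero entire function $s_i\circ\hat f^j\circ\hat\Psi\circ\gamma$ is bounded on left half-planes, because $\gamma$ is. It has no zeros with $\re\zeta>x_0$, by Proposition~\ref{prop:avoid} and Lemma~\ref{lem:divisors}(3). The Blaschke condition on the half-plane $\re\zeta<x_0+1$ shows that its zeros $\zeta_k$, counted with multiplicity, satisfy $\sum_k(1+|\zeta_k|^2)^{-1}<\infty$. So it is the product of an entire function of finite order and an exponential. By Lemma~\ref{lem:borel}, $R_0\circ f^j\circ\psi$ has finite order. This proves the claim.

Since $R_0$ has a zero or a pole along some $D_i$, at least one of any $N+2$ defective divisors is vertical for $\pi_1$. A horizontal defective divisor would have infinitely many preimages, all horizontal and defective. So there is none, and $\pi_1$ is parabolic by Lemma~\ref{lem:divisors}(4).
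\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{The minimal parabolic fibration}
The identity is a parabolic fibration. So there is one with $r=\dim Y$ minimal, and we apply the preceding sections to it.

\begin{prop}\label{prop:bounded}
Consider the maps $\gamma:\bD\to\bC^N$ such that $\Psi\circ\gamma$ is an orbifold map and $\gamma(0)$ lies in a given bounded set. If $r<N$, assume also that $\Psi\circ\gamma$ is not contained in $P_f$. Then the components $\gamma'$ form a locally bounded family.
\end{prop}

\begin{proof}
Suppose not. Then $r\ge1$, and Lemma~\ref{lem:WV} gives a nonconstant limit $c'=(c_ie^{a_i\zeta})_{i\le r}$ of maps $\Lambda'^{-n_k}\circ\gamma_k'\circ\tau_k$. By Lemma~\ref{lem:orbifold}(2), each $\Psi\circ\Lambda^{-n_k}\circ\gamma_k$ is an orbifold map.

If $r=N$, then $\Psi\circ c'$ is an orbifold map by Lemma~\ref{lem:orbifold}(1). If $r<N$, then $\Psi\circ\Lambda^{-n_k}\circ\gamma_k$ is not contained in $P_f$, so $\Lambda'^{-n_k}\circ\gamma_k'$ is liftable by (L2). Hence $c'$ is liftable, and $\Psi\circ(c',0)$ is an orbifold map by (L1). In both cases Theorem~\ref{thm:key} contradicts the minimality of $r$.
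\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The holomorphy of $\pi$ and assertion (1) were proved in Section~\ref{sec:poincare}. For (2), write the curve as $\Psi\circ\gamma$ by Lemma~\ref{lem:lift}. Proposition~\ref{prop:bounded}, applied to the discs $z\mapsto\gamma(tz)$ with $t>0$, shows that $\gamma'$ is bounded, hence constant.

Finally, (L1) applies to every parabolic fibration $\pi_2$. It shows that a nonempty open subset of $\bP^N$ is foliated by pieces of fibers of $\pi_2$ lying in orbifold images of affine spaces. By (2), $\pi$ is constant on those not contained in $P_f$. So $\pi$ factors through $\pi_2$, and uniqueness follows.
\end{proof}

\subsection{Complete hyperbolicity}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Clearly (1) implies (2), and (2) implies (3) by (L1).

Assume (3), so that $r=N$. Every compact subset of $X^\circ$ is contained in the image under $\Psi$ of a bounded set. By Lemma~\ref{lem:lift} and Proposition~\ref{prop:bounded}, the derivative at $0$ of an orbifold disc is bounded as long as its center stays in a compact subset of $X^\circ$. So there is a continuous Hermitian metric on $X^\circ$, with distance $\delta_0$, for which all orbifold discs are $1$-Lipschitz.

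Let $\rho$ be as in \eqref{eq:rho}, and put
\[
h(x):=\min\{\rho^+(w)\mid\Psi(w)=x\},\qquad\rho^+:=\max(\rho,0).
\]
The sublevel sets of $h$ are compact, and $h$ is upper semicontinuous because $\Psi$ is open. So $h$ is continuous and proper on $X^\circ$.

Suppose that $\Psi\circ\gamma$ is an orbifold disc and $\rho(\gamma(0))\ge0$. Put $n=\lfloor\rho(\gamma(0))\rfloor$. Then $\Psi\circ\Lambda^{-n}\circ\gamma$ is an orbifold disc, and $\Lambda^{-n}\gamma(0)$ lies in the compact set $\{0\le\rho\le1\}$. Since $\rho\circ\gamma=n+\rho\circ\Lambda^{-n}\circ\gamma$, Proposition~\ref{prop:bounded} bounds the differential of $\rho\circ\gamma$ at $0$ by a constant independent of $\gamma$. Composing with automorphisms of $\bD$, we see that $\rho^+\circ\gamma$ is $C$-Lipschitz whenever $\Psi\circ\gamma$ is an orbifold disc. By Lemma~\ref{lem:lift}, an orbifold disc lifts through any point of a fiber of $\Psi$, in particular through one realizing the minimum. So $h$ is $C$-Lipschitz along orbifold discs. The distance
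\[
\delta(x,y):=\frac{\delta_0(x,y)+|h(x)-h(y)|}{1+C}
\]
has the properties required in (1).

Suppose that (3) fails, so that $r<N$. A small polydisc in $\bC^r$ lifts to $W_n'$. This gives a holomorphic map $\bD^r\times\bC^{N-r}\to X_n$ of generic rank $N$. By the theorem of Kobayashi--Ochiai, no such map exists when $X_n$ is of general type; see \cite[Ch.~7]{Kobayashi}.

Finally, assume that (2) holds and that $E$ is finite. Suppose that $X_n$ is not hyperbolic for infinitely many $n$. By Brody's theorem \cite[\S3.6]{Kobayashi}, these $X_n$ contain nonconstant entire curves, whose projections to $\bP^N$ are nonconstant. Brody's reparametrization lemma turns the projections into maps from discs of radii tending to infinity, which still lift to $X_n$, and of which a subsequence converges to a nonconstant entire curve. The limit is an orbifold map by Lemma~\ref{lem:orbifold}(1). It is not contained in the finite set $E$, so it lies in $X^\circ$ by Lemma~\ref{lem:lift}. This contradicts (2).
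\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Put $U=\bP^N\setminus P_f\subset X^\circ$. Every $\varpi_n$ is unramified over $U$, so every disc in $U$ is an orbifold disc. Hence the Kobayashi pseudodistance satisfies $d_U\ge\delta$. This gives the hyperbolicity of $U$, and the hyperbolic embedding modulo $E$.

A $d_U$-Cauchy sequence converges to a point $x\in X^\circ$. Suppose that $x\in P_f$, and let $s$ be a local equation of $P_f$ with $|s|<1$. A disc in $U$ centered near $x$ maps a fixed smaller disc into the domain of $s$, because it is $1$-Lipschitz for $\delta$. By the Schwarz lemma for the punctured disc, $\log(-\log|s|)$ is Lipschitz near $x$ for the Kobayashi--Royden metric of $U$. It is then bounded along the sequence, which is absurd. So $x\in U$.
\end{proof}

\subsection{Maps without exceptional set}

\begin{prop}\label{prop:generaltype}
If $E=\varnothing$ and there is a defective divisor $D$, then $X_n$ is of general type for all large $n$.
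\end{prop}

\begin{proof}
Choose $n\ge j$ with $e_{f^j}(D)<\nu_n(f^j(D))$. The divisor $D_k:=(f^k)^*D$ is reduced, since $\nu(D)=1$. There is a finite map $\sigma:X_{n+k}\to\bP^N$ with $f^{j+k}\circ\sigma=\varpi_{n+k}$. Along every prime divisor over $D_k$, its ramification index is $\nu_{n+k}(f^j(D))/e_{f^j}(D)\ge2$.

Since $E=\varnothing$, the currents $d^{-k}[D_k]$ converge to $(\deg D)\,T$, by Dinh--Sibony \cite[Th.~1.1]{DS08}. The current $T$ has zero Lelong numbers. By upper semicontinuity of Lelong numbers, the largest multiplicity $M_k$ of $D_k$ at a point is $o(d^k)$. Put $\Theta:=D_k/(2M_k)$. For large $k$, the divisor $K_{\bP^N}+\Theta$ is ample. The pair $(\bP^N,\Theta)$ is canonical, because $\Theta$ has multiplicity at most one at every point; see \cite[Ch.~6]{KSC}.

Let $\tilde X$ be a resolution of $X_{n+k}$, with the induced map $\tilde\sigma:\tilde X\to\bP^N$. The valuation of a prime divisor of $\tilde X$ restricts to $b$ times a divisorial valuation $v$ of $\bC(\bP^N)$. Its coefficient in $K_{\tilde X}-\tilde\sigma^*(K_{\bP^N}+\Theta)$ is $b\,a(v)-1$, where $a(v)$ is the log discrepancy of $v$ for $(\bP^N,\Theta)$. If $v$ is a component of $\Theta$, then $a(v)\ge1/2$ and $b\ge2$. Otherwise $a(v)\ge1$. So this divisor is effective and $K_{\tilde X}$ is big. The later members of the tower are finite covers of $X_{n+k}$, so they are also of general type.
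\end{proof}

\begin{prop}\label{prop:lattes}
If $E=\varnothing$ and there is no defective divisor, then $f$ is a Latt\`es map.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:divisors}(4), the map from $\bP^N$ to a point is a parabolic fibration. The associated Poincar\'e map $\Psi$ is surjective, so all weights $\nu(D)$ are finite by Lemma~\ref{lem:product}(2).

We check that $f$ is PCF. Suppose that a postcritical divisor has an infinite orbit $(D_i)$. By \eqref{eq:parabolic}, every component of $f^{-1}(D_i)$ is critical or postcritical. These divisors form finitely many forward orbits, and two infinite orbits merge at most once. So $f^*D_i=D_{i-1}$ for all large $i$. This gives $\deg D_i=\deg D_{i-1}/d$ for all large $i$, which is impossible.

Thus $\Delta:=\sum_D(1-1/\nu(D))D$ is a finite sum. By \eqref{eq:parabolic}, $f^*\Delta-\Delta$ is the ramification divisor of $f$, so $\deg\Delta=N+1$. Choose a meromorphic $b$-canonical form $\eta$ with divisor $-b\Delta$. Then $f^*\eta$ is a constant multiple of $\eta$. By Lemma~\ref{lem:product}(2), $\Psi^*\eta$ is holomorphic. Since $\bP^N$ is the image under $\Psi$ of a bounded set, the measure $|\eta|^{2/b}$ has finite mass. Normalize it to a probability measure $m$. Then $f^*m=d^Nm$, so $m=\mu$ by \eqref{eq:equi}. Hence $\mu$ is absolutely continuous. By the theorem of Berteloot--Dupont~\cite{BDu}, this happens only for Latt\`es maps.
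\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $f$ is a Latt\`es map, no $X_n$ is hyperbolic, by \S\ref{subsec:lattes}. Otherwise there is a defective divisor, by Proposition~\ref{prop:lattes}. Then $X_n$ is of general type for all large $n$ by Proposition~\ref{prop:generaltype}, and it is Kobayashi hyperbolic for all large $n$ by Theorem~\ref{thm:B}.
\end{proof}

\end{document}
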